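\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\BT}{\mathbb T}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}\newcommand{\CG}{\mathcal G}
\newcommand{\fp}{\mathfrak p}\newcommand{\fl}{\mathfrak l}\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\sT}{\mathsf T}\newcommand{\sU}{\mathsf U}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Nm}{Nm}
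\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Sel}{Sel}
\newcommand{\ad}{\mathrm{ad}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Mordell--Weil ranks in radical towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any odd prime and $m\neq 0,\pm1$ any rational number. We prove that some abelian variety over $\BQ$ has infinite rank over $\BQ(m^{1/p^\infty})$. This follows from a nonvanishing theorem for Heegner points which is uniform along the cyclotomic tower.
\end{abstract}
\maketitle

\section{Introduction}
By a radical tower we mean the union $\BQ(m^{1/p^\infty})$ of the real fields $\BQ(m^{1/p^n})$, where $p$ is an odd prime and $m\ne0,\pm1$ is rational. Over the cyclotomic $\BZ_p$-extension, every abelian variety is expected to have finite rank \cite{Ma}, and this is known for elliptic curves over $\BQ$ \cite{Ka,Ro}. In radical towers, root numbers and Selmer groups predict unbounded ranks; see \cite{Do,CFKS,MR} and the survey \cite{CKD}. The problem is to produce the points. Darmon and Tian \cite{DT} proposed Heegner points on a different Shimura curve at each layer, but their nontriviality was left conditional, and we know of no published unconditional example of a radical tower with infinite rank. We show that every radical tower is an example.

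\begin{thm}\label{main}
Let $p$ be an odd prime and $m\neq0,\pm1$ a rational number. There is an abelian variety $A$ over $\BQ$ such that
\[\rank A(\BQ(m^{1/p^n}))\geq (p-1)n-O(1).\]
In particular $A$ has infinite rank over $\BQ(m^{1/p^\infty})$.
\end{thm}

The variety $A$ is a Weil restriction of an elliptic curve. Let $K_n=\BQ(\mu_{p^n})$, let $F_n$ be its maximal real subfield, and put $K=K_1$, $F=F_1$. A character of $\Gal(\ov\BQ/K_n)$ is \emph{anticyclotomic} if, as an idele class character, it is trivial on the ideles of $F_n$. An elliptic curve $E/\BQ$ of squarefree conductor $pN$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $E$ is split multiplicative at $p$, with Tate period $q_E=p^au$, where $u\in\BZ_p^\times$ and $u^{p-1}\not\equiv1 \bmod p^2$;
\item[(b)] the representation $\bar\rho$ on $E[p]$ has image $\GL_2(\BF_p)$ and is ramified at every prime dividing $N$;
\item[(c)] $-N$ is not a square modulo $p$.
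\end{itemize}
Admissible curves exist for every $p$ (Lemma \ref{exist}). Theorem \ref{main} is deduced from the following result.

\begin{thm}\label{main2}
Let $E$ be admissible and let $S$ be a finite set of primes not dividing $pN$. There is a finite abelian extension $H/K$, of degree prime to $p$, with the following property. Let $n\geq2$, and let $\chi$ be an anticyclotomic character of $K_n$ of $p$-power order, unramified outside $S\cup\{p\}$, whose local component at $p$ is nontrivial. Let $K_\chi/K_n$ be the extension cut out by $\chi$. Then $\chi$, viewed as a character of $\Gal(HK_\chi/HK_n)$, occurs in $E(HK_\chi)\otimes\BC$.
\end{thm}

The point is that $H$ depends on neither $n$ nor $\chi$. Nothing is assumed about Selmer groups, $L$-values, Iwasawa invariants or the regularity of $p$. The price is the field $H$: we do not prove the predictions of \cite{CFKS,DT} for $E$ over the radical tower itself. We also say nothing about $p=2$.

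Following Bertolini and Darmon \cite{BD}, we detect Heegner points in the component group at a multiplicative prime, where they become toric periods on a definite quaternion algebra. Over the single field $F$, such a period can be made prime to $p$ by the method of Vatsal \cite{Va} and Cornut--Vatsal \cite{CV}. To pass from $F$ to all $F_n$ we count fixed points of the $p$-group $\Gal(F_n/F)$, using the Brauer homomorphism of Treumann and Venkatesh \cite{TV}. This is useful only if the primitive eigenform of $E$ over $F_n$ is nonzero modulo $p$ on the fixed points. We prove this in Theorem \ref{restrict}, using Taylor--Wiles primes and Brochard's freeness criterion \cite{Br}. The last step, which rules out torsion by a Galois relation, is of the kind introduced by Heegner and Birch \cite{Bi}.

\section{Galois actions on Shimura sets}
\subsection{Shimura sets and eigenforms}
Fix an admissible curve $E$. Write $\BA_n$ for the finite adeles of $F_n$ and $\fp$ for the unique prime of $F_n$ above $p$; its residue field is $\BF_p$. For a prime $w\nmid pN$ of $F_n$, let $q_w$ be its norm and $a_w$ the trace of Frobenius of $E$. The commutator subgroup of $\GL_2(\BF_p)$ is $\SL_2(\BF_p)$, so
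\begin{equation}\label{image}
\bar\rho(G_{K_n})=\SL_2(\BF_p),\qquad \bar\rho(G_{F_n})=\{g:\det g=\pm1\}.
\end{equation}
Note also that $-1$ is in the commutator subgroup of $\SL_2(\BF_p)$, even for $p=3$.

Let $\Sigma$ be the set of primes of $F$ which divide $N$ and are inert in $K$. The quadratic character of $K/F$ is the Legendre symbol on the units at $\fp$, and is unramified at the other finite places. Evaluating it at $N$ gives $(-1)^{\#\Sigma}=(\frac Np)$. By (c), there is a totally definite quaternion algebra $D$ over $F$ whose finite ramification set is $\Sigma\cup\{\fp\}$. Fix an embedding $K\subset D$ and consider the algebraic groups over $F$
\[G=D^\times/F^\times,\qquad T=K^\times/F^\times,\qquad D^1=\ker(\mathrm{nrd}).\]
At each finite place $v$ where $D$ splits, identify $D_v$ with $\mathrm M_2(F_v)$ so that $\CO_{K,v}\subset \mathrm M_2(\CO_v)$, with $K_v$ diagonal if $v$ splits in $K$. Since $F_n/F$ is Galois of odd degree, $D\otimes F_n$ ramifies exactly above the places where $D$ does.

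Let $U_n=\prod_w U_{n,w}\subset G(\BA_n)$, where $U_{n,w}$ is
\begin{itemize}
\item the whole compact group $G(F_{n,\fp})$ if $w=\fp$;
\item the image of the units of the maximal order if $w$ lies above $\Sigma$;
\item the standard Iwahori subgroup at the other $w\mid N$;
\item $\PGL_2(\CO_w)$ otherwise.
\end{itemize}
For a compact open subgroup $V$, put $X_n(V)=G(F_n)\backslash G(\BA_n)/V$. This set is finite, and a \emph{form over $F_n$} is a function on such a set. We write $gf$ for the right translate of $f$ by $g$, and $\sT_w$ for the usual Hecke operator.

By modularity, cyclic base change and the Jacquet--Langlands correspondence, there is a form
\[\varphi_n:X_n(U_n)\longrightarrow\BZ,\qquad \sT_w\varphi_n=a_w\varphi_n\quad(w\nmid pN),\]
whose values have no common factor. It is invariant under $G(F_{n,\fp})$ because the reduction at $p$ is split. By multiplicity one it is unique up to sign. The group $\Gamma=\Gal(F_n/F)$ is cyclic of odd order $p^{n-1}$, and $E$ is defined over $\BQ$. Hence $\varphi_n$ is $\Gamma$-invariant.

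We say that an $\ov\BF_p$-valued form $f$ over $F_n$ is \emph{of type $E$} if, for some $j\geq n$, we have $\sT_wf=a_wf$ for almost all $w$ splitting completely in $K_j$. Linear combinations of right translates of such an $f$ are again of type $E$.

\begin{lem}\label{ihara}
Let $f\neq0$ be of type $E$. Then $f$ is not invariant under $D^1(\BA_n)$. If $D$ splits at $w$, then $f$ is not fixed by the stabilizers of two distinct vertices of the tree of $\PGL_2(F_{n,w})$.
\end{lem}
\begin{proof}
Two distinct vertex stabilizers generate a group containing the image of $\SL_2(F_{n,w})$. By strong approximation, a form invariant under this group is invariant under $D^1(\BA_n)$. Such a form satisfies $\sT_v^2f=(q_v+1)^2f$ for almost all $v$. By \eqref{image}, infinitely many $v$ split completely in $K_j$ and have $a_v\equiv0\bmod p$. These give $4f=0$.
\end{proof}

For $w\nmid pN$ with uniformizer $\varpi$, put $\sU_w=\sum_{b\bmod\varpi}\left(\begin{smallmatrix}\varpi&b\\0&1\end{smallmatrix}\right)$ and $\iota_w=\left(\begin{smallmatrix}1&0\\0&\varpi\end{smallmatrix}\right)$. On $\PGL_2(\CO_w)$-invariant forms, $\sT_w=\sU_w+\iota_w$ and $\sU_w\iota_w=q_w$. Suppose that such a form $f\ne0$ is of type $E$ with $\sT_wf=a_wf$, and that $\alpha^2-a_w\alpha+q_w=0$ in $\ov\BF_p$. Then
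\begin{equation}\label{stab}
(\alpha-\iota_w)f\neq0,\qquad (\sU_w-\alpha)(\alpha-\iota_w)f=0,
\end{equation}
the first assertion being a case of Lemma \ref{ihara}.

\subsection{Fixed points}
Let $R$ be $G$ or $T$. For any field $L\supset F$, Hilbert's Theorem 90 shows that the boundary map $H^1(L,R)\to\mathrm{Br}(L)[2]$ has trivial kernel. Therefore
\begin{equation}\label{h90}
H^1(\Gal(L'/L),R(L'))=1\quad\text{for $L'/L$ Galois of odd degree.}
\end{equation}
We call a $\Gamma$-stable compact open subgroup $V=\prod V_w\subset R(\BA_n)$ \emph{good} if some $V_w$ has order prime to $p$, and each $w$ satisfies at least one of the following:
\begin{itemize}
\item[1.] $w$ lies above a prime of $F$ which splits completely in $F_n$;
\item[2.] $V_w$ has order prime to $p$;
\item[3.] $V_w=R(F_{n,w})$;
\item[4.] $w\neq\fp$, and $V_w$ is the group of points of a parahoric group scheme defined over the completion of $\CO_F$.
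\end{itemize}
Then $H^1(\Gamma,V)=1$. This follows from Shapiro's lemma, using \eqref{h90} in case 3 and Lang's theorem in case 4.

\begin{lem}\label{fixed}
If $V$ is good, the natural map
\[R(F)\backslash R(\BA_1)/V^\Gamma\longrightarrow \big(R(F_n)\backslash R(\BA_n)/V\big)^\Gamma\]
is bijective.
\end{lem}
\begin{proof}
The group $R(F_n)\rtimes\Gamma$ acts on $\mathcal Y=R(\BA_n)/V$. The stabilizers in $R(F_n)$ are finite, and their order is prime to $p$ because they embed in every $V_w$. Suppose the $R(F_n)$-orbit of $y$ is $\Gamma$-stable. A Sylow $p$-subgroup of the stabilizer of $y$ in $R(F_n)\rtimes\Gamma$ then maps isomorphically onto $\Gamma$. By \eqref{h90} it is conjugate to $\Gamma$. So the orbit meets $\mathcal Y^\Gamma$, which equals $R(\BA_1)/V^\Gamma$ since $H^1(\Gamma,V)=1$. This proves surjectivity.

If two points of $\mathcal Y^\Gamma$ lie in one orbit, the elements of $R(F_n)$ carrying the first to the second form a $\Gamma$-set of cardinality prime to $p$. It has a fixed point, which proves injectivity.
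\end{proof}

For a form $f$ over $F_n$, let $\res f$ be its restriction to $G(\BA_1)$. The next lemma is the case of the Brauer homomorphism \cite{TV} that we need.

\begin{lem}\label{brauer}
Let $v$ be a prime of $F$ which splits completely in $F_n$. Let $t=\sum_i c_ig_i\in\ov\BF_p[G(F_v)]$, and let $t_w$ be its copy at $w\mid v$. For every $\Gamma$-invariant $\ov\BF_p$-valued form $f$,
\[\res\Big(\prod_{w\mid v}t_w\cdot f\Big)=\sum_i c_i^{\#\Gamma}g_i\res f.\]
\end{lem}
\begin{proof}
Evaluate the left side at a point of $G(\BA_1)$ and expand it as a sum over tuples $(i_w)_{w\mid v}$. The terms are constant on $\Gamma$-orbits of tuples, so only the constant tuples contribute.
\end{proof}

\section{Nonvanishing of the restricted eigenforms}
\begin{thm}\label{restrict}
For every $n$, the reduction of $\res\varphi_n$ modulo $p$ is a nonzero form of type $E$ on $X_1(U_1)$.
\end{thm}
It is of type $E$ by Lemma \ref{brauer}. The rest of this section proves that it is nonzero. We fix $n\ge2$ and put $k=\BF_{p^2}$ and $O=W(k)$.

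\subsection{A freeness criterion}
The following lemma and its proof are essentially due to Brochard \cite{Br}.

\begin{lem}\label{free}
Let $B$ be a finite local $k$-algebra with residue field $k$ and maximal ideal $\fm=(x_1,\dots,x_s)$. Let $y_i=\sum_ja_{ij}x_j$, for $1\le i\le s$, satisfy $y_i^p=0$. Let $M\neq0$ be a finite $B$-module which is free over $k[Y_1,\dots,Y_s]/(Y_1^p,\dots,Y_s^p)$, with $Y_i$ acting as $y_i$. Then
\begin{itemize}
\item[1.] $\det(a_{ij})\prod_i y_i^{p-1}\cdot z\neq0$ for every $z\in M\setminus\fm M$;
\item[2.] $M$ is free over $B$, of rank $\dim_kM[\fm]$.
\end{itemize}
\end{lem}
\begin{proof}
Let $I=(y_1,\dots,y_s)$. By the freeness assumption, $\prod y_i^{p-1}$ induces an isomorphism $M/IM\simeq M[I]$, and
\begin{equation}\label{indep}
\textstyle\sum_i y_iz_i=0\ \Longrightarrow\ z_i\in IM\text{ for all }i.
\end{equation}
Let $C_\bullet=\bigwedge^\bullet B^s\otimes M$ be the Koszul complex with $\partial e_j=x_j$. Put $f_i=\sum_j a_{ij}e_j$, so that $\partial f_i=y_i$. Suppose that $\det(a_{ij})z\in IM$. We claim that
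\[f_1\wedge\dots\wedge f_l\otimes z\in IC_l+\partial C_{l+1}\qquad(0\le l\le s).\]
This holds for $l=s$. If it holds for $l\ge1$, write the element as $\sum_i y_ic_i+\partial c$ and apply $\partial$. Comparing coefficients of $y_l$ by \eqref{indep} gives the claim for $l-1$. For $l=0$ it says that $z\in\fm M$. This proves the first assertion.

In particular $\det(a_{ij})\ne0$ in $B/I$. By Wiebe's criterion \cite[Theorem 2.3.16]{BH}, $B/I$ is a complete intersection and this determinant spans its socle. Choose a surjection $B^g\to M$ with $g$ minimal. The induced map $(B/I)^g\to M/IM$ is injective on the socle by the first assertion, so it is bijective. Thus
\[\dim M=p^sg\dim B/I\geq g\dim B,\]
and $M\simeq B^g$. Finally $M[\fm]\simeq(M/IM)[\fm]$ has dimension $g$.
\end{proof}

\subsection{Auxiliary primes}
Let $\ad$ be the space of trace zero endomorphisms of $E[p]\otimes k$. At $p$, the representation $\bar\rho$ is the extension of $1$ by $\mu_p$ given by $q_E$. Let $\fn\simeq k(1)$ be the corresponding line of nilpotent elements in $\ad$. For a finite set $Q$ of primes of $F$ not dividing $pN$, let $\Sel_Q\subset H^1(F,\ad)$ consist of the classes which are unramified outside $Q\cup\{\fp\}$ and vanish in $H^1(F_\fp,\ad/\fn)$.

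\begin{lem}\label{TW}
There is a nonempty $Q$ with $\dim\Sel_Q=\#Q$ such that every $v\in Q$ splits completely in $K_n$ and $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues.
\end{lem}
\begin{proof}
This is the Taylor--Wiles argument; see \cite[\S\S2.3, 2.8]{DDT}. Put $d=[F:\BQ]$. Since $\mu_p\not\subset F_\fp$, we have $h^0(F_\fp,\fn)=0$, $h^1(F_\fp,\fn)=d+1$ and $h^0(F_\fp,\ad/\fn)=1$. So the local condition at $\fp$ has dimension $d+h^0(F_\fp,\ad)$. In the Greenberg--Wiles formula, $\fp$ therefore contributes $d$, each real place $-1$, and each prime of $Q$ contributes $1$. It remains to choose $Q$ so that the dual Selmer group vanishes.

Let $\Omega=K_n(E[p])$. Then $H^1(\Gal(\Omega/F),\ad(1))=0$. For $p\neq5$ this follows from $H^i(\SL_2(\BF_p),\ad)=0$ for $i=0,1$. For $p=5$, the scalar $2\in\bar\rho(G_{F_n})$ gives a central element acting on $\ad(1)$ by $-1$. Hence a nonzero class $\xi\in H^1(F,\ad(1))$ is nonzero on $G_\Omega$, and $\xi(G_\Omega)$ spans $\ad(1)$ by irreducibility.

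Take $\sigma\in G_{K_n}$ with $\bar\rho(\sigma)$ of order $4$. After multiplying $\sigma$ by an element of $G_\Omega$, we have $\xi(\sigma)\notin(\sigma-1)\ad(1)$. By Chebotarev's theorem, $\xi$ is locally nonzero at some prime of the required kind. Finitely many such primes kill the dual Selmer group.
\end{proof}

The congruence condition in (a) is used only in the next lemma.

\begin{lem}\label{descend}
If a class in $H^1(F_\fp,\ad)$ vanishes in $H^1(F_{n,\fp},\ad/\fn)$, then it vanishes in $H^1(F_\fp,\ad/\fn)$.
\end{lem}
\begin{proof}
The invariants of $\ad/\fn$ over $F_{n,\fp}$ form the line of diagonal matrices. So the image of our class in $H^1(F_\fp,\ad/\fn)$ is inflated from a homomorphism $\eta:\Gamma\to k$. Its coboundary in $H^2(F_\fp,\fn)$ is zero, because it comes from $H^1(F_\fp,\ad)$. On the other hand, this coboundary is $\pm2\,\eta\cup q_E$. The Artin symbol of $q_E\in F_\fp^\times$ acts on $\mu_{p^\infty}$ through $u^{\pm(p-1)/2}$, so it generates $\Gamma$ by (a). Hence $\eta=0$.
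\end{proof}

\subsection{The Hecke algebras}
Fix $Q=\{v_1,\dots,v_r\}$ as in Lemma \ref{TW}. By \eqref{image} we may also choose a prime $\fr\nmid pN$ of $F$, split completely in $F_n$, such that $q_\fr\equiv-1\bmod p$ and the ratio of the eigenvalues of $\bar\rho(\mathrm{Frob}_\fr)$ is not $\pm1$. For each $v\in Q\cup\{\fr\}$ choose an eigenvalue $\alpha_v\in k$.

Let $V_0\subset U_n$ be obtained by imposing Iwahori level above $Q\cup\{\fr\}$. For $w$ above $Q$, the ratio of the diagonal entries maps $V_{0,w}$ onto the order $p$ quotient $\Delta_w$ of $(\CO_w/w)^\times$. Let $V$ be the kernel of $V_0\to\Delta=\prod_w\Delta_w$. We choose generators $\delta_w$ of $\Delta_w$, and uniformizers, compatibly with $\Gamma$. The Iwahori subgroups above $\fr$ have order prime to $p$. Hence $V$ is good and $\Delta$ acts freely on $X_n(V)$.

Let $\mathbf T_n$ be the polynomial ring over $O$ on the following operators:
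\begin{itemize}
\item $\sT_w$, for $w$ above the primes $v\notin Q\cup\{\fr\}$, $v\nmid pN$, which split completely in $F_n$;
\item $\sU_w$, for $w$ above $Q\cup\{\fr\}$;
\item $\delta_w$, for $w$ above $Q$.
\end{itemize}
It has the $\Gamma$-stable maximal ideal $\fm_n=(p,\sT_w-a_w,\sU_w-\alpha_v,\delta_w-1)$. Let $M_n$ be the localization at $\fm_n$ of the module of $O$-valued functions on $X_n(V)$. It is free over $O[\Delta]$. Let $\BT_n$ be the image of $\mathbf T_n$ in its endomorphism ring. By \eqref{stab},
\begin{equation}\label{Phi}
\Phi=\prod_{v\in Q\cup\{\fr\}}\ \prod_{w\mid v}(\alpha_v-\iota_w)\cdot(\varphi_n\bmod p)
\end{equation}
is a nonzero element of $(M_n/p)[\fm_n]$.

\begin{prop}\label{hecke}
There are $r$ elements of $\BT_n/p$ whose $\Gamma$-conjugates generate its maximal ideal. Moreover, $\Phi$ spans $(M_n/p)[\fm_n]$.
\end{prop}
\begin{proof}
We use the Galois representations of Hilbert modular forms and local-global compatibility, as in \cite[\S\S4--5]{Gee}. The primes $w$ with $\sT_w\in\mathbf T_n$ have density one. So every automorphic representation $\pi$ contributing to $M_n$ is infinite-dimensional, with residual representation $\bar\rho$.

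Each $\pi$ contributes exactly one line. Indeed, $\pi_w$ is a character where $D$ ramifies. At the other $w\mid N$ it is special, because $\bar\rho$ is ramified there. Above $Q\cup\{\fr\}$, the conditions on the eigenvalues force $\pi_w$ to be a principal series, unramified if $w\mid\fr$. Its $V_w$-invariants are then two-dimensional, and $\sU_w\equiv\alpha_v$ singles out a line. Consequently $\BT_n$ is reduced and
\begin{equation}\label{rankone}
\rank_OM_n=\rank_O\BT_n.
\end{equation}

Since $\bar\rho|_{G_{F_n}}$ is absolutely irreducible, it lifts to $\rho:G_{F_n}\to\GL_2(\BT_n)$ with cyclotomic determinant and $\operatorname{tr}\rho(\mathrm{Frob}_w)=\sT_w$. The traces generate $\BT_n$: above $Q\cup\{\fr\}$, the representation $\rho$ splits into two residually distinct characters, which determine $\sU_w$ and $\delta_w$. Hence the tangent space $\mathfrak t$ of $\BT_n/p$ embeds $\Gamma$-equivariantly in $H^1(F_n,\ad)$.

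Its classes are unramified away from $pN$ and $Q$. They are also unramified at $w\mid N$. There inertia acts through a single unipotent element which is nontrivial modulo $\fm_n$, and such an element is conjugate to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. At $\fp$, each $\rho_\pi$ is an extension of the trivial character by the cyclotomic character \cite{Wi}. These characters are distinct modulo $p$. Diagonalizing an element on which they differ modulo $p$, we see that $\rho$ has the same shape over $\BT_n$. So the classes in $\mathfrak t$ vanish in $H^1(F_{n,\fp},\ad/\fn)$.

Now $H^1(F_n,\ad)^\Gamma=H^1(F,\ad)$, and $F_n/F$ is unramified outside $\fp$. By Lemma \ref{descend}, $\mathfrak t^\Gamma\subset\Sel_Q$. Thus the $\Gamma$-coinvariants of the cotangent space have dimension at most $r$. As $k[\Gamma]$ is local, Nakayama's lemma gives the first assertion.

We may therefore apply Lemma \ref{free} to $M_n/p$, with $s=r\cdot\#\Gamma$ and the elements $\delta_w-1$. It shows that $M_n/p$ is free over $\BT_n/p$, of rank $\dim (M_n/p)[\fm_n]$. This rank is one by \eqref{rankone}.
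\end{proof}

\begin{proof}[Proof of Theorem \ref{restrict}]
Let $\mathbf T$ be the polynomial ring over $O$ on the corresponding operators $\sT_v,\sU_v,\delta_v$ of $F$. Let $\nu:\mathbf T_n/p\to\mathbf T/p$ be the surjective ring homomorphism which sends each operator at $w\mid v$ to the operator at $v$, and $c\in k$ to $c^{\#\Gamma}$. Put $\Nm(t)=\prod_{\sigma\in\Gamma}\sigma t$. By a \emph{transfer} we mean a sum $\sum_{\sigma\in\Gamma/\Gamma'}\sigma t$, where $t$ is fixed by a proper subgroup $\Gamma'$. For every $\Gamma$-invariant function $f:X_n(V)\to k$,
\begin{equation}\label{Br}
\res(tf)=0\ \text{ if $t$ is a transfer},\qquad \res(\Nm(t)f)=\nu(t)\res f\ \text{ for all }t.
\end{equation}
The first formula holds because $p$ divides $[\Gamma:\Gamma']$. The second holds for scalars and variables by Lemma \ref{brauer}, and is preserved by products. It is preserved by sums because $\Nm(t+t')-\Nm(t)-\Nm(t')$ is a sum of transfers.

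Put $M=\res((M_n/p)^\Gamma)$. Choose $e\in\mathbf T_n/p$ acting as the projector onto $M_n/p$; then $\Nm(e)$ acts in the same way. By Lemma \ref{fixed}, every $k$-valued function on $X_1(V^\Gamma)$ is the restriction of an invariant one. So by \eqref{Br}, $\nu(e)$ acts on these functions as a projector with image $M$. In particular $M$ is free over $k[\prod_i\Delta_{v_i}]$.

We have $M\neq0$. Indeed, $\alpha_v^{\#\Gamma}$ is again an eigenvalue of $\bar\rho(\mathrm{Frob}_v)$. Applying \eqref{stab} to $\varphi_1$ gives a nonzero function killed by $\nu(\fm_n)$, and $\nu(e)$ fixes it. By \eqref{Br}, $\nu$ induces a surjection from $\BT_n/p$ onto the image $B$ of $\mathbf T/p$ in $\mathrm{End}(M)$.

Lift the elements of Proposition \ref{hecke} to $x_1,\dots,x_r\in\mathbf T_n/p$, and choose $w_i\mid v_i$. There are $a_{ij}^\tau\in\mathbf T_n/p$ such that, in $\BT_n/p$,
\begin{equation}\label{matrix}
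\sigma(\delta_{w_i}-1)=\sum_{j=1}^r\sum_{\tau\in\Gamma}\sigma\big(a_{ij}^{\sigma^{-1}\tau}\big)\,\tau(x_j)\qquad(1\le i\le r,\ \sigma\in\Gamma).
\end{equation}
(Choose them for $\sigma=1$ and conjugate.) Applying $\nu$, we find that the maximal ideal of $B$ is generated by the $\nu(x_j)$, and that in $B$
\[\delta_{v_i}-1=\sum_jb_{ij}\,\nu(x_j),\qquad b_{ij}=\sum_\tau\nu(a_{ij}^\tau).\]

Let $\mathbf d\in\mathbf T_n/p$ be the determinant of the matrix in \eqref{matrix}, with rows $(i,\sigma)$ and columns $(j,\tau)$. Expand it as a sum over permutations, on which $\Gamma$ acts by conjugation. The nontrivial orbits contribute transfers. A fixed permutation has the form $(i,\sigma)\mapsto(\pi(i),\sigma\tau_i)$. Its sign is that of $\pi$, since $\#\Gamma$ is odd, so it contributes $\mathrm{sgn}(\pi)\prod_i\Nm(a_{i,\pi(i)}^{\tau_i})$. Hence, for invariant $f$, the form
\[\Psi=\mathbf d\prod_{v\in Q}\prod_{w\mid v}(\delta_w-1)^{p-1}f\]
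satisfies
\[\res\Psi=\det(b_{ij})\prod_{i}(\delta_{v_i}-1)^{p-1}\res f.\]
By the first part of Lemma \ref{free}, applied to $B$ and $M$, we can choose $f\in(M_n/p)^\Gamma$ with $\res\Psi\neq0$.

By Cramer's rule, each $\mathbf d\,\tau(x_j)$ lies in the ideal of $\BT_n/p$ generated by the $\delta_w-1$. So $\fm_n$ kills $\Psi$, and $\Psi$ is a multiple of $\Phi$ by Proposition \ref{hecke}. Thus $\res\Phi\neq0$. By \eqref{Phi} and Lemma \ref{brauer}, $\res\Phi$ is a linear combination of translates of $\res\varphi_n\bmod p$, which is therefore nonzero.
\end{proof}

\section{The toric periods}
\subsection{The bottom layer}
Let $v\nmid pN$ be a prime of $F$, and let $o$ be the standard vertex of the tree at $v$. A vertex has \emph{conductor} $c$ if its multiplier ring in $K_v$ is $\CO_v+v^c\CO_{K,v}$. The conductor of $h_v\in G(F_v)$ is that of $h_vo$. If $c\geq1$, the stabilizer of the vertex in $T(F_v)$ is a pro-$\ell$ group, where $\ell$ is the residue characteristic. This remains true after any unramified extension of $F_v$.

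We quote the following case of \cite[Theorem 2.9 and Corollary 2.10]{CV}.

\begin{thm}[Cornut--Vatsal]\label{CV}
Let $\fl\nmid pN$ be a prime of $F$, and let $U'\subset G(\BA_1)$ be a compact open subgroup with component $\PGL_2(\CO_\fl)$ at $\fl$. Let $\lambda_1,\dots,\lambda_e\in T(\BA_1)$ have $\fl$-components which are pairwise distinct modulo $T(F)$. Let $h_\fl\in G(F_\fl)$ have sufficiently large conductor. Then for all $t\in T(\BA_1)$ and $s_1,\dots,s_e\in D^1(\BA_1)$, there is $t'\in T(\BA_1)$ such that $\lambda_it'h_\fl$ and $\lambda_ith_\fl s_i$ have the same image in $X_1(U')$ for every $i$.
\end{thm}

Let $S_F$ be the set of primes of $F$ above $S$, and fix a prime $\fl\nmid 2pN$ outside $S_F$. For $h\in G(\BA_1)$ put
\[V_n(h)=T(\BA_n)\cap hU_nh^{-1},\qquad C_n(h)=T(F_n)\backslash T(\BA_n)/V_n(h).\]

\begin{prop}\label{bottom}
Let $\varphi:X_1(U_1)\to\BF_p$ be nonzero and of type $E$. There is an element $h=t\prod_{v\in S_F\cup\{\fl\}}h_v$, with $t\in T(\BA_1)$ and every $h_v$ of positive conductor, such that
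\[\sum_{c\in C_1(h)[p^\infty]}\varphi(ch)\neq0.\]
\end{prop}
\begin{proof}
We first choose $h_v$ for $v\in S_F$. Let $P_v$ be the Sylow $p$-subgroup of $\CO_{K,v}^\times/\CO_v^\times$, which is finite. We claim that for every nonzero $\PGL_2(\CO_v)$-invariant form $f$ of type $E$, there is $h_v$ of conductor $2$ with $\sum_{c\in P_v}ch_vf\neq0$.

Write $f_{go}=gf$. Let $J$ be the kernel of reduction on $\PGL_2(\CO_v)$; its order is prime to $p$. For a neighbour $z$ of $o$, label its other neighbours $z_b$ by $b\in\CO_v/v$, so that $J$ acts on them by translation through a surjection $\tau_z:J\to\CO_v/v$. For $z\neq z'$ the pair $(\tau_z,\tau_{z'})$ is surjective: in a suitable basis it is given by the two off-diagonal entries.

Take $z$ of conductor one. By Lemma \ref{ihara} the forms $f_{z_b}$ are not all equal. So $f'=\sum_b\epsilon(b)f_{z_b}\neq0$ for some nontrivial additive character $\epsilon$ with values in $\ov\BF_p^\times$. The vertices $cz$, for $c\in P_v$, are distinct. Hence the forms $cf'$ are eigenvectors of $J$ with distinct characters, and their sum is nonzero. Thus $\sum_cf_{cz_b}\ne0$ for some $b$, which proves the claim.

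Applying the claim at each $v\in S_F$ in turn, we obtain $h_0=\prod_{v\in S_F}h_v$ such that
\[\psi=\sum_{c\in P_0}ch_0\varphi\neq0,\qquad P_0=\prod_{v\in S_F}P_v.\]
Let $V^\fl$ be the part of $V_1(h_0)$ away from $\fl$. The profinite group $T(F)\backslash T(\BA_1)/V^\fl$ has an open subgroup of order prime to $p$, so its Sylow $p$-subgroup $P$ is finite.

An element of $T(F)V^\fl$ with trivial $\fl$-component lies in $V^\fl$. It follows that $P_0$ embeds in $P$. It also follows that if $\lambda\in T(\BA_1)$ has trivial $\fl$-component and represents an element of $P$, then a $p$-power of $\lambda$ lies in $V^\fl$. Outside $S_F$ the components of $V^\fl$ are maximal compact, so $\lambda\in P_0V^\fl$. Therefore representatives $\lambda_1,\dots,\lambda_e$ of $P/P_0$ satisfy the hypothesis of Theorem \ref{CV}. Fix $h_\fl$ of positive conductor as in that theorem, for a level $U'$ of $\psi$.

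By Lemma \ref{ihara}, $\psi$ is nonconstant on some coset $gD^1(\BA_1)$. Since $K/F$ ramifies at $\fp$, class field theory gives
\[\BA_1^\times=F_+^\times\cdot \mathrm N_{K/F}\big((K\otimes_F\BA_1)^\times\big)\cdot F_\fp^\times,\]
where $F_+^\times=\mathrm{nrd}(D^\times)$ is the group of totally positive elements. As $\psi$ is invariant under $G(F_\fp)$, we may take $g\in\lambda_1T(\BA_1)h_\fl$. In Theorem \ref{CV}, let $s_1$ vary and keep the other $s_i$ equal to $1$. We find that the function
\[t\longmapsto\sum_{i}\psi(\lambda_ith_\fl)=\sum_{c\in P}\varphi(cth_0h_\fl)\]
is not constant. Choose $t$ where it is nonzero and put $h=th_0h_\fl$. The $\fl$-component of $V_1(h)$ has order prime to $p$, so $P$ maps isomorphically onto $C_1(h)[p^\infty]$.
\end{proof}

\subsection{The higher layers}\label{higher}
There are only finitely many functions $X_1(U_1)\to\BF_p$. For each nonzero $\varphi$ of type $E$ among them, fix $h_\varphi$ as in Proposition \ref{bottom}. Let $H_\varphi/K$ be the abelian extension with Galois group $C_1(h_\varphi)/C_1(h_\varphi)[p^\infty]$. \emph{We define $H$ to be the compositum of the fields $H_\varphi$.} It depends only on $E$ and $S$, and its degree is prime to $p$.

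Now fix $n$. By Theorem \ref{restrict}, $\varphi=\res\varphi_n\bmod p$ is one of these functions. Put $h=h_\varphi$, $V_n=V_n(h)$ and $C_n=C_n(h)$. Let $C_n^0$ be the inverse image of $C_1[p^\infty]$ under the norm map $C_n\to C_1$. By class field theory, $C_n^0$ corresponds to the extension $H_\varphi K_n/K_n$.

\begin{prop}\label{period}
We have $T(F_n)\cap V_n=1$, and the integer $\theta_n=\sum_{c\in C_n^0}\varphi_n(ch)$ is prime to $p$.
\end{prop}
\begin{proof}
The map $x\mapsto x/\bar x$ embeds the finite group $T(F_n)\cap V_n$ in $\mu_{2p^n}$. This group also embeds in a component of $V_n$ above $\fl$, whose order is prime to $2p$. So it is trivial.

The components of $V_n$ have order prime to $p$ above $S_F\cup\{\fl\}$, equal $T(F_{n,\fp})$ at $\fp$, and are maximal compact subgroups of unramified tori elsewhere. Thus $V_n$ is good, and $C_n^\Gamma=C_1$ by Lemma \ref{fixed}. On $C_1$ the norm map is the $\#\Gamma$-th power, so $(C_n^0)^\Gamma=C_1[p^\infty]$. The function $c\mapsto\varphi_n(ch)$ is $\Gamma$-invariant, and therefore
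\[\theta_n\equiv\sum_{c\in C_1[p^\infty]}\varphi(ch)\not\equiv0\bmod p.\qedhere\]
\end{proof}

\section{Reduction of Heegner points}
In this section $n\geq2$, and we keep the notation of Section \ref{higher}.

\subsection{The Shimura curve}
Let $\mathbf B$ be the quaternion algebra over $F_n$ obtained from $D\otimes F_n$ by changing the invariants at $\fp$ and at one real place. Fix an embedding $K_n\subset\mathbf B$, and identify the two algebras over the finite adeles away from $\fp$, compatibly with $K_n$. Let $\widetilde U\subset(\mathbf B\otimes\BA_n)^\times$ be the inverse image of the product of $U_n^\fp$ and an Iwahori subgroup at $\fp$. Let $U^\flat$ be a compact open normal subgroup of $\widetilde U$, Iwahori at $\fp$ and sufficiently small elsewhere. Let $Y/F_n$ be the Shimura curve of level $U^\flat$, and $J_Y$ its Jacobian.

The space $\Hom_{F_n}(J_Y,E)\otimes\BC$ is the space of $U^\flat$-invariants in the Jacquet--Langlands transfer to $\mathbf B^\times$ of the representation of $E/F_n$; see \cite[\S3.2]{YZZ}. So $\Hom_{F_n}(J_Y,E)^{\widetilde U}$ has rank one. Let $f$ be a generator; it is not divisible by $p$ in $\Hom_{F_n}(J_Y,E)$.

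The geometric components of $Y$ are defined over an abelian extension of $F_n$. Choose a prime $w_0$ away from the level which splits completely in this extension and has $\bar\rho(\mathrm{Frob}_{w_0})=-1$. Then $\sT_{w_0}$ preserves each component, and $\kappa=a_{w_0}-q_{w_0}-1\equiv-4\bmod p$. Define
\[\phi:Y\longrightarrow E,\qquad y\longmapsto f\big((\sT_{w_0}-q_{w_0}-1)y\big).\]
This morphism is defined over $F_n$ and induces $\kappa f$ on $J_Y$. It is $\widetilde U$-invariant, and $\phi(\sT_wy)=a_w\phi(y)$ for almost all $w$.

Write $[z_0,g]$, with $g\in(\mathbf B\otimes\BA_n)^\times$, for the CM points attached to $K_n$. By Shimura's reciprocity law, with a suitable normalization of the Artin map, a finite idele $t$ of $K_n$ sends $[z_0,g]$ to $[z_0,tg]$.

For fixed $g^\fp$, the point $\phi([z_0,g])$ is a function of the oriented edge defined by $g_\fp$ in the tree of $\PGL_2(F_{n,\fp})$. Since $f$ is an Iwahori vector of the Steinberg representation, this function is \emph{harmonic}. That is, it changes sign when an edge is reversed, and sums to zero over the edges leaving a vertex.

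As $K_n/F_n$ ramifies at $\fp$, the group $T(F_{n,\fp})$ preserves one unoriented edge $e_0$ and exchanges its ends. For $c\geq1$, it acts transitively on the set $\mathcal E_c$ of the $2p^c$ edges which point away from $e_0$ and end at distance $c$ from it. The sum of a harmonic function over $\mathcal E_c$ does not depend on $c$. For $c=1$ it is minus the sum over the two orientations of $e_0$. Therefore
\begin{equation}\label{harm}
\sum_{g_\fp\in\mathcal E_c}\phi([z_0,g^\fp g_\fp])=0.
\end{equation}

\subsection{The supersingular annuli}
Fix an embedding $\ov\BQ\subset\BC_p$. Normalize $\ord$ so that a uniformizer $\varpi$ of $F_{n,\fp}$ has valuation $1$. We use the following facts from \cite{Ca}, \cite[\S10]{Ja} and \cite[\S3]{CV}.
\begin{itemize}
\item[(Y1)] The curve $Y$ has a regular semistable model at $\fp$, on which the Hecke correspondences away from $\fp$ are \'etale. Its points carry an isogeny $\alpha$ of degree $p$ between divisible $\CO_\fp$-modules of dimension one and height two. Each geometric connected component of the special fibre has two irreducible components, crossing at the supersingular points. The local equation there is $uu'=\varpi$, where $u=\Lie\alpha$ up to a unit.
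\item[(Y2)] The supersingular points form the Shimura set of $(D\otimes F_n)^\times$ of level $U^{\flat,\fp}$ and maximal compact level at $\fp$, compatibly with the Hecke action away from $\fp$. The CM points reduce to supersingular points. There is a finite idele $t_0$ of $K_n$ such that the reduction of $[z_0,g]$ has a representative whose part away from $\fp$ is $t_0g^\fp$.
\item[(Y3)] The isogeny $\alpha$ at $[z_0,g]$ depends only on $g_\fp$. The tree is the tree of lattices in the rational Tate module of a formal $\CO_\fp$-module with multiplication by $K_{n,\fp}$, and $\alpha$ is the isogeny given by the edge $g_\fp$.
\end{itemize}
The points reducing to a supersingular point $x$ form an annulus, with radial coordinate $\beta=\ord(\Lie\alpha)\in(0,1)$.

\begin{lem}\label{radius}
If $g_\fp\in\mathcal E_c$, then $\beta([z_0,g])=1/(2p^c)$.
\end{lem}
\begin{proof}
This belongs to the theory of quasi-canonical liftings \cite{Gr}; here is a direct argument. By (Y3), $\beta$ is a $T(F_{n,\fp})$-invariant function on oriented edges. An isogeny and its reverse compose to $\varpi$, so $\beta(e)+\beta(\bar e)=1$. Up to a unit, $\Lie\alpha$ is the product of the coordinates of the nonzero points of $\ker\alpha$. The product over all nonzero $\varpi$-torsion points has valuation $1$, so $\beta$ sums to $1$ over the $p+1$ edges leaving a vertex. By symmetry $\beta=1/2$ on $e_0$, and each step outwards divides $\beta$ by $p$.
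\end{proof}

The Tate uniformization gives a $\Gal(\ov\BQ_p/\BQ_p)$-invariant homomorphism
\[\varrho:E(\BC_p)=\BC_p^\times/q_E^\BZ\longrightarrow\BQ/\BZ,\qquad z\longmapsto\ord(z)/\ord(q_E).\]

\begin{prop}\label{slope}
There is $\gamma\in\BQ\setminus p\BZ_{(p)}$ such that, for every $y\in Y(\BC_p)$ with supersingular reduction $x$,
\[\varrho(\phi(y))\equiv\gamma\,\varphi_n(x)\,\beta(y)\bmod\BZ_{(p)}.\]
\end{prop}
\begin{proof}
We use Berkovich spaces over $\BC_p$ \cite[Chapter 4]{Be}. The map $\varrho$ extends to the retraction of $E^{\mathrm{an}}$ onto its skeleton $\BR/\BZ$, and $Y^{\mathrm{an}}$ retracts onto the dual graph of the special fibre. On a residue disc or annulus, $\phi$ lifts to an invertible analytic function. Its valuation is constant on a disc and affine in $\beta$ on an annulus. So $\varrho\circ\phi$ factors through the dual graph, and on the annulus of $x$
\[\varrho(\phi(y))=b+s(x)\beta(y),\qquad s(x)\in\BQ,\]
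where $b$ is the value at the vertex $\beta=0$. By (Y1), $\sT_{w_0}$ preserves every vertex. Hence $\kappa b=0$, so $b\equiv0\bmod\BZ_{(p)}$.

The centre and the Hecke correspondences away from $\fp$ preserve $\beta$. So by (Y2), $s$ is a form on $G$ of level $U_n^\fp$ away from $\fp$, with $\sT_ws=a_ws$ for almost all $w$. By multiplicity one, $s=\gamma\varphi_n$ with $\gamma\in\BQ$.

Suppose that $\gamma\in p\BZ_{(p)}$. A loop in the dual graph maps to a loop in $\BR/\BZ$ whose degree is a signed sum of values $s(x)$. This integer is then divisible by $p$. So $\phi$ lifts through the covering $\BG_m/q_E^{p\BZ}\to\BG_m/q_E^\BZ$, which is an isogeny of degree $p$. It follows that $\kappa f$, and hence $f$, is not surjective on $p$-adic Tate modules. As $E[p]$ is irreducible over $F_n$, the image lies in $pT_pE$. Then $f$ is divisible by $p$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
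Regard $\chi$ as a character of $T(F_n)\backslash T(\BA_n)$. It is trivial on $V_n^\fp$, since it has $p$-power order and is unramified outside $S\cup\{p\}$. Choose $g_\fp\in\mathcal E_c$, with $c$ so large that $\chi$ is also trivial on the stabilizer $V_c$ of this edge in $T(F_{n,\fp})$. Put
\[\widetilde C=T(F_n)\backslash T(\BA_n)/V_n^\fp V_c,\qquad y_t=\phi([z_0,\,t\cdot t_0^{-1}h^\fp\cdot g_\fp])\quad(t\in\widetilde C),\]
where $t_0$ is taken with trivial $\fp$-component. By Proposition \ref{period}, the kernel $Z$ of $\widetilde C\to C_n$ is $T(F_{n,\fp})/V_c$, of order $2p^c$. By (Y2), Lemma \ref{radius} and Proposition \ref{slope},
\begin{equation}\label{value}
\varrho(y_t)\equiv\frac{\gamma\,\varphi_n(th)}{2p^c}\bmod\BZ_{(p)}.
\end{equation}

Let $L=H_\varphi K_\chi$ and $\CG=\Gal(L/H_\varphi K_n)$. This is a cyclic $p$-group on which $\chi$ is faithful. The inverse image $\widetilde C^0\subset\widetilde C$ of $C_n^0$ maps onto $\CG$. The image $\mathcal I$ of $Z$ is the decomposition group at $p$, and it is nontrivial by the assumption on $\chi$. Define the Heegner point
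\[P=\sum_{t\in\ker(\widetilde C^0\to\CG)}y_t\in E(L).\]
Since $\widetilde C^0$ is a union of cosets of $Z$, formula \eqref{harm} gives
\begin{equation}\label{trace}
\sum_{\sigma\in\CG}P^\sigma=0.
\end{equation}
Now take representatives of $\CG/\mathcal I$. Their inverse image in $\widetilde C^0$ meets each coset of $Z$ in exactly $2p^c/\#\mathcal I$ elements. So \eqref{value} gives
\begin{equation}\label{comp}
\sum_{\sigma\in\CG/\mathcal I}\varrho(P^\sigma)\equiv\frac{\gamma\,\theta_n}{\#\mathcal I}\bmod\BZ_{(p)}.
\end{equation}

Let $\tau\in\mathcal I$ have order $p$, and suppose that $P^\tau-P$ is torsion. Since $L/K_n$ is abelian, $\bar\rho(G_L)$ contains $-1$, so $E(L)[p]=0$. Hence $\tau$ fixes $jP$ for some integer $j$ prime to $p$. The point $P'=\sum_{\sigma\in\CG/\langle\tau\rangle}(jP)^\sigma$ satisfies $pP'=0$ by \eqref{trace}, and so $P'=0$. But $\varrho$ is $\mathcal I$-invariant, so \eqref{comp} gives
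\[\varrho(P')\equiv\frac{j\gamma\,\theta_n}{p}\bmod\BZ_{(p)}.\]
This is nonzero by Propositions \ref{period} and \ref{slope}, a contradiction.

Thus $P^\tau-P$ has infinite order, and some faithful character of $\CG$ occurs in $E(L)\otimes\BC$. This representation is defined over $\BQ$, so all faithful characters occur, including $\chi$. Finally, restriction identifies $\Gal(HK_\chi/HK_n)$ with $\CG$, since $[H:K]$ is prime to $p$.
\end{proof}

\section{The ranks in radical towers}
\begin{lem}\label{exist}
For every odd prime $p$ and every finite set $S$ of primes different from $p$, infinitely many admissible elliptic curves have good reduction at all primes in $S$.
\end{lem}
\begin{proof}
Consider $E_t:y^2+xy=x^3+t$, where $t=pt_1$ and $t_1$ is a positive integer. It has $c_4=1$ and discriminant $-t(1+432t)$. If this discriminant is squarefree, then $E_t$ has conductor $pN$ with $N=t_1(1+432t)$, and $\bar\rho$ is ramified at every prime dividing $N$. The reduction at $p$ is split multiplicative. From $q_E=j^{-1}+744j^{-2}+\cdots$ we get
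\[q_E/p\equiv-t_1+312\,p\,t_1^2\bmod p^2,\qquad N\equiv t_1\bmod p.\]
Choose $t_1\bmod p$ so that (c) holds. Replacing $t_1$ by $t_1+p$ changes $q_E/p$ by $-p$ modulo $p^2$, so some lift modulo $p^2$ satisfies (a). For each $\ell\in S$, choose $t_1\bmod\ell$ so that $\ell\nmid t(1+432t)$. By the squarefree sieve for two linear polynomials, the discriminant is squarefree for a positive proportion of the $t_1$ in the resulting progression.

The map $t\mapsto j(E_t)$ has degree two, and $\PSL_2(\BF_p)$ has no subgroup of index two. So the geometric monodromy group of $E_t[p]$ maps onto $\PSL_2(\BF_p)$, and hence equals $\SL_2(\BF_p)$. By Hilbert's irreducibility theorem \cite[\S9.7]{Se}, $\bar\rho$ is surjective for all integers $t$ outside a set of density zero.
\end{proof}

For $m\in\BQ^\times$, let $\chi_{m,n}$ be the Kummer character of $K_n(m^{1/p^n})/K_n$. It has odd order and complex conjugation inverts it, so it is anticyclotomic. Since $H^1((\BZ/p^n\BZ)^\times,\mu_{p^n})=0$, its order is that of $m$ in $\BQ^\times/\BQ^{\times p^n}$. For the same reason, its component at $p$ is trivial only if $m\in\BQ_p^{\times p^n}$. If $m\neq\pm1$, this happens for only finitely many $n$.

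\begin{proof}[Proof of Theorem \ref{main}]
After shifting $n$, we may assume that $m$ is not a $p$-th power. Let $S$ be the set of primes other than $p$ occurring in $m$. Choose $E$ by Lemma \ref{exist} and $H$ by Theorem \ref{main2}. Put $L_n=HK_n(m^{1/p^n})$. Since $[H:\BQ]$ is prime to $p$,
\[\Gal(L_n/H)=\mu_{p^n}\rtimes\Gamma,\]
where $\Gamma\simeq\Gal(K_n/K)$ is the subgroup fixing $H(m^{1/p^n})$.

Let $W_n\subset E(L_n)\otimes\BC$ be the sum of the eigenspaces of the faithful characters of $\mu_{p^n}$. For large $n$, Theorem \ref{main2} gives $\dim W_n\geq(p-1)p^{n-1}$. The group $\Gamma$ permutes the faithful characters freely, so $\dim W_n^\Gamma\geq p-1$. The space $W_n^\Gamma$ lies in $E(H(m^{1/p^n}))\otimes\BC$ and meets $E(H(m^{1/p^{n-1}}))\otimes\BC$ trivially. Hence, for all large $n$,
\[\rank E(H(m^{1/p^n}))\geq\rank E(H(m^{1/p^{n-1}}))+p-1.\]
Let $A$ be the Weil restriction of $E_H$ to $\BQ$. The fields $H$ and $\BQ(m^{1/p^n})$ have coprime degrees, so $A(\BQ(m^{1/p^n}))=E(H(m^{1/p^n}))$. The theorem follows.
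\end{proof}

Since one field $H$ serves for all characters at once, the growth is exponential when there are several radicals.

\begin{coro}
Let $p$ be an odd prime and let $\ell_1,\dots,\ell_d$ be distinct primes, with $d\geq2$. There is an abelian variety $A$ over $\BQ$ such that, for all large $n$,
\[\rank A\big(\BQ(\ell_1^{1/p^n},\dots,\ell_d^{1/p^n})\big)\gg p^{(d-1)n}.\]
\end{coro}
\begin{proof}
Take $S=\{\ell_1,\dots,\ell_d\}\setminus\{p\}$, and choose $E$, $H$ and $A$ as before. The characters $\chi_{m,n}$, with $m\in\langle\ell_1,\dots,\ell_d\rangle$, form a group isomorphic to $(\BZ/p^n\BZ)^d$. Those with trivial component at $p$ form a subgroup of index $\gg p^n$. So $\gg p^{dn}$ of them have order $p^n$ and satisfy the hypotheses of Theorem \ref{main2}. The group $\Gamma$, of order $p^{n-1}$, permutes them freely. Taking $\Gamma$-invariants as above gives the bound.
\end{proof}

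\end{document}
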